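\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,framed}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Top}{\operatorname{top}}
\newcommand{\dist}{\operatorname{dist}}

\title{\textbf{Massively Parallel Connectivity\\ Below the $\log\log n$ Barrier}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study graph connectivity in the model of Massively Parallel Computation (MPC) with local space $O(n^{\delta})$ and linear global space. For a graph with $n$ vertices, $m$ edges, and components of diameter at most $D$, the state of the art is $O(\log D+\log\log_{m/n}n)$ rounds, both with randomization (Behnezhad et al., FOCS'19) and without it (Coy and Czumaj, STOC'22). The second term has been removed for forests (Balliu et al., SODA'23).

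We improve this bound in two ways. First, we give a deterministic algorithm that finds the components and a spanning forest in $O(\log D+\log\log_{m/n}h)$ rounds if the graph has no $K_h$ minor. This is never worse than the earlier bound, and it is $O(\log D)$ on every proper minor-closed class. Second, we give a randomized algorithm that finds the components of an \emph{arbitrary} graph in $O((\log D+\log\log\log n)^2\cdot\log\log\log n)$ rounds. Whether $O(\log D)$ rounds suffice for all graphs remains open.
\end{abstract}

\section{Introduction}

The \emph{Massively Parallel Computation} (MPC) model of Karloff et al.\ \cite{KSV10} describes systems such as MapReduce and Spark. The input is spread over machines with $\mathcal S$ words of memory each. In one synchronous round, every machine computes on its own data, and then sends and receives at most $\mathcal S$ words. For a graph with $n$ vertices and $m$ edges, we consider \emph{low local space}, $\mathcal S=O(n^{\delta})$ for an arbitrary constant $0<\delta<1$, together with \emph{linear global space}, meaning $O(m+n)$ words over all machines.

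Connectivity is a central problem in this setting. Let $D$ be the largest diameter of a component. PRAM simulation solves the problem in $O(\log n)$ rounds, and propagating the smallest identifier solves it in $O(D)$ rounds. Andoni et al.\ \cite{ASSWZ18} obtained $O(\log D\cdot\log\log_{m/n}n)$ rounds, and Behnezhad et al.\ \cite{BDELM19} improved this to
\begin{equation}\label{eq:old}
O(\log D+\log\log_{m/n}n).
\end{equation}
Both algorithms are randomized. The main theorem of Coy and Czumaj \cite{CC22} achieves \eqref{eq:old} deterministically, and Fischer et al.\ \cite{FGG22} reduced its total computation to near-linear. Under the 1-vs-2 cycles conjecture, $\Omega(\log D)$ rounds are needed even on forests; see \cite{BDELM19,CC22,BLMOU23} for the exact formulations and ranges of $D$.

This leaves the second term of \eqref{eq:old}, which dominates on sparse graphs with $D=\log^{o(1)}n$. Balliu et al.\ \cite{BLMOU23} single out its removal as a major question, and they settle it for forests, where $O(\log D)$ rounds suffice. Constant-round algorithms are known for planar graphs given with a drawing \cite{HT23,CZ24}. We know of no earlier improvement of this term for general graphs, or for planar graphs without a drawing.

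\subsection{Our contribution}

Our first result replaces $n$ in \eqref{eq:old} by the order of the smallest excluded clique minor.

\begin{framed}\noindent
\textbf{Main Theorem 1 (Theorem \ref{thm:det}).} \emph{Let $G$ have $n$ vertices, $m$ edges, components of diameter at most $D$, and no $K_h$ minor. The components and a spanning forest of $G$ can be found deterministically in $O(\log D+\log\log_{m/n}h)$ MPC rounds, with local space $O(n^\delta)$ and global space $O(m+n)$.}
\end{framed}

Every graph excludes $K_{n+1}$, so this contains the main theorem of \cite{CC22}. It also gives a spanning forest, for which \cite{CC22} states the bound $O(\log D\cdot\log\log_{m/n}n)$. The number of rounds is $O(\log D)$ whenever $h\le 2^{D^{O(1)}}$. In particular, the round bound of \cite{BLMOU23} extends from forests to planar graphs, graphs of bounded treewidth, and all other proper minor-closed classes.

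Our second result assumes nothing about the graph.

\begin{framed}\noindent
\textbf{Main Theorem 2 (Theorem \ref{thm:rand}).} \emph{Let $G$ have $n$ vertices, $m$ edges, and components of diameter at most $D$. With high probability, the components of $G$ can be found in
\[
O\big((\log D+\log\log\log n)^2\cdot\log\log\log n\big)
\]
MPC rounds, with local space $O(n^\delta)$ and global space $O(m+n)$.}
\end{framed}

For sparse graphs with $D=\log\log n$, the earlier bounds give $O(\log\log n)$ rounds, which is exponential in $\log D$. Here we obtain $O((\log\log\log n)^3)$. More generally, the new bound is $O(\log^3D)$ for all $D\ge\log\log n$, and it is $o(\log\log n)$ whenever $\log D=o(\sqrt{\log\log n/\log\log\log n})$. Hence the $\log\log n$ term is not inherent in linear global space.

The algorithms need to know neither $D$ nor $h$. They fall short of the ideal statement, $O(\log D)$ rounds for all graphs, and we do not know how to derandomize the second one.

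\subsection{Our approach}

The algorithms of \cite{ASSWZ18,BDELM19,CC22} repeatedly raise the space available per vertex from $b$ to $b^{1+\Omega(1)}$. They therefore pass through $\log\log n$ scales, one after another. We run this process only briefly, to gain some initial space (Section~\ref{sec:reduce}). We show that it can be made to contract connected subgraphs, so that its result is a minor of $G$.

If $G$ excludes a minor, the contracted graph has few edges as well as few vertices. We then double the lengths of explicitly stored paths (Section~\ref{sec:det}). To keep their number small, each vertex refuses to look beyond a few \emph{blockers}. This generalizes the balanced exponentiation of \cite{BLMOU23}, with weak coloring numbers in place of the structure of a tree.

For general graphs we work on all scales at once. Our tool is a \emph{selector}, a random ranking of the vertices that has few ranks and yet few ties at the top of any fixed set. A selector is valid for a range of scales. It yields sparse covers of arbitrary auxiliary graphs (Section~\ref{sec:covers}). Using such covers of random subgraphs of $G$, we merge selectors for two overlapping ranges into a selector for almost their union (Section~\ref{sec:merge}). After $O(\log\log\log n)$ merging stages, one selector spans all scales. The diameter enters through a simple fact: any large set of vertices in a shallow tree has many edge-disjoint paths to a common ancestor, and even a very sparse random subgraph keeps some of them.

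\section{Preliminaries}

\subsection{Graph connectivity}

We assume that $n$ is sufficiently large, and we put $N=2(m+n)$. Both $n$ and $N$ always refer to the original input. Local space is always $O(n^\delta)$, and \emph{space} means global space. The \emph{diameter} of a graph is the largest diameter of a component. The integer $D$, with $2\le D\le n$, is an upper bound on the diameter of $G$. Logarithms are binary, $\log\log_b x$ stands for $\log(2+\log x/\log b)$, and the base $m/n$ is read as $2+m/n$.

To \emph{find a forest} means to find its edges and to label each vertex by its tree. Contracting the trees gives a minor of diameter at most $D$. We delete loops and parallel edges, let each edge remember one original edge, and set isolated vertices aside. If successive contractions leave no edge, then the contracted edges form a spanning forest of $G$, and the composed labels identify the components.

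\subsection{Basic techniques on low space MPC}

Sorting and prefix sums take $O(1)$ deterministic rounds in linear space \cite{GSZ11}. So do removing duplicates, aggregating records by a key, and passing one word along every edge. Listing all pairs of records that agree on a key takes $O(1)$ rounds, in space linear in the input and output. We also use graph exponentiation \cite{LW10}: if all balls of radius $r$ have at most $s$ vertices, then they can be collected in $O(\log r)$ rounds with $s^{O(1)}$ words per vertex.

\begin{lemma}[{\cite[Section 3.1]{CC22}}]\label{lem:stars}
In a graph without isolated vertices, one can deterministically find vertex-disjoint stars whose contraction leaves at most a $99/100$ fraction of the vertices, in $O(1)$ rounds and linear space.
\end{lemma}

Leaders are selected as in \cite{CC22,FGG22}. We include the short proof because we need it for very small sets.

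\begin{lemma}\label{lem:hit}
Let $4\le s\le n^{\delta/2}$. Given at most $q$ sets of size $s$ in a universe of size at most $q$, where $q\le n$, one can deterministically find a set of size at most $3q/\sqrt s$ that meets all of them. This takes $O(1)$ rounds and linear space, and $O(\log n)$ instances can be solved simultaneously.
\end{lemma}

\begin{proof}
Let $p\in[1/\sqrt s,2/\sqrt s)$ be a power of two. Select each element with probability $p$, pairwise independently, using a seed of $O(\log n)$ bits. Then add one element of every missed set. By Chebyshev's inequality, a set is missed with probability at most $1/(ps)$. Hence the number of selected elements plus the number of missed sets has expectation at most $3q/\sqrt s$.

This cost is a sum of terms, each of which one machine can evaluate for every seed. Fix the seed $\lfloor\frac\delta4\log n\rfloor$ bits at a time. In each step, sum the conditional expectations over all machines for every possible extension, and keep the best extension.
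\end{proof}

\section{Reducing the number of vertices by contracting a forest}\label{sec:reduce}

In this section we prove the following lemma, which both algorithms use.

\begin{lemma}\label{lem:reduce}
Let $2\le b\le B$. Let $Q$ have diameter at most $D$, at most $N$ edges, and at most $N/b$ vertices. One can deterministically find a forest in $Q$ whose contraction leaves at most $N/B$ non-isolated vertices, in $O(\log D+\log\log_bB)$ rounds and space $O(N)$.
\end{lemma}

The algorithm is a truncated variant of that of \cite{BDELM19}. Its clusters need not be connected in $Q$, so we first show how to repair this.

\begin{lemma}\label{lem:unroll}
Let $F_0=\emptyset,F_1,\dots,F_t$ be sets of vertex pairs of a graph $Q$. Suppose each pair in $F_i$ is stored with a walk of length at most $c$ that joins it in $E(Q)\cup F_{i-1}$, where $c\ge2$ and $c^t\le n^{O(1)}$. Let $U\subseteq V(Q)$ be such that every vertex outside $U$ is paired in $F_t$ with a vertex of $U$. Then one can deterministically find a forest of $Q$ that covers $V(Q)$ and has exactly one vertex of $U$ in each tree, in $O(t\log c)$ rounds and linear space.
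\end{lemma}

\begin{proof}
For $i=t,\dots,0$ we construct $\phi_i:V(Q)\to\{0,\dots,c^{t-i}\}$, which vanishes exactly on $U$. We also give each $v\notin U$ a parent $p$ with $pv\in E(Q)\cup F_i$ and $\phi_i(p)<\phi_i(v)$. For $i=t$ this is immediate.

To pass from $i$ to $i-1$, each $v\notin U$ takes the walk $p=w_0,w_1,\dots,w_s=v$ stored with its parent pair; an edge of $Q$ is its own walk. For each $j\ge1$, it offers to $w_j$ the value $c\phi_i(p)+j$ and the parent $w_{j-1}$. Every vertex outside $U$ accepts its smallest offer. Then $\phi_{i-1}\le c\phi_i$ everywhere. Along each of these walks we thus have $\phi_{i-1}(w_{j-1})\le c\phi_i(p)+j-1$ for all $j\ge1$. So every accepted parent has a smaller value.

For $i=0$ the parents form a forest of $Q$ with roots $U$ and depth at most $c^t$. Pointer jumping labels its trees.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reduce}]
We may assume that $B\le2N$. Put
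\[
\varepsilon=\delta/8,\qquad I=\Big\lceil\log_{1+\varepsilon/4}\tfrac{\log B}{\log b}\Big\rceil,\qquad t=I+\lceil\log D\rceil .
\]
Let $b_0=b(3t)^{4/\varepsilon}$, $b_{i+1}=b_i^{1+\varepsilon/4}$, and $s_i=\lceil b_i^{\varepsilon}\rceil$. Note that $b_I\ge B$. After $O(1+\log t)$ applications of Lemma~\ref{lem:stars}, we may assume that $Q$ has at most $N/b_0$ vertices.

We maintain a graph $Y$, a level for each of its vertices, and a surjection $\rho:V(Q)\to V(Y)$. Initially $Y=Q$, all levels are $0$, and $\rho$ is the identity. In a \emph{move}, every vertex $v$ picks a vertex $\mu(v)$ of highest level in its closed neighborhood, breaking ties by smallest identifier. Then $Y$ is replaced by its image under $\mu$, and $\rho$ by $\mu\circ\rho$.

\begin{framed}\noindent
\textbf{Algorithm 1: Reducing the number of vertices.} Repeat $t$ times:
\begin{enumerate}
\item A vertex of level $i<I$ is \emph{heavy} if it has at least $s_i$ neighbors of level $i$, and \emph{light} otherwise. Each light vertex joins all pairs of its neighbors of its own level.
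\item Each heavy vertex of level $i$ picks $s_i$ neighbors of level $i$. For each $i<I$, hit these sets using Lemma~\ref{lem:hit}, and promote the hitting set to level $i+1$.
\item Perform two moves.
\end{enumerate}
\end{framed}

Let $n_i$ be the number of vertices that ever have level $i$. Since $n_{i+1}\le3tn_i/\sqrt{s_i}$ and $b_i^{\varepsilon/4}\ge3t$, induction gives $n_i\le N/b_i$. In particular, $s_i\le n^{\delta/2}$ on every nonempty level, as Lemma~\ref{lem:hit} requires. Step~1 adds at most $t\sum_{i<I}n_is_i^2=O(t^2Nb_0^{-3/4})$ edges in total.

\begin{claim}
Let $0\le i\le I$ and $0\le j\le\lceil\log D\rceil$, and let $W$ be a walk in $Q$ of length at most $2^j$. After $i+j$ iterations, either $\rho(W)$ is a clique of $Y$, or all its vertices have level at least $i$.
\end{claim}

\begin{proof}
Each outcome persists once it holds, and the cases $i=0$ and $j=0$ are trivial. Note also that a vertex within distance $r\ge1$ of level at least $i$ is mapped by a move to within distance $r-1$ of level at least $i$.

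Let $i,j\ge1$, and split $W$ at a vertex $x$ into two walks of length at most $2^{j-1}$. Consider the state after $i+j-1$ iterations, and put $y=\rho(x)$. By the claim for $(i-1,j)$, we may assume that all of $\rho(W)$ has level at least $i-1$. By the claim for $(i,j-1)$, each half is mapped to a clique or to levels at least $i$.

If some half is of the second kind, then $y$ has level at least $i$ and is adjacent to all vertices of $\rho(W)$ of level $i-1$. One move then suffices. Otherwise $\rho(W)$ lies in the closed neighborhood of $y$. If $\rho(W)$ contains a vertex of level at least $i$, or if $y$ is heavy, then this neighborhood contains such a vertex after Step~2, and two moves suffice. In the remaining case, Step~1 turns $\rho(W)$ into a clique.
\end{proof}

After $t$ iterations, any two vertices in one component of $Y$ are therefore adjacent, or both have level $I$. Perform one more move. A component without vertices of level $I$ shrinks to a single vertex, and every other component is mapped into level $I$. Let $U$ be the final vertex set. A forest with one vertex of $U$ per tree leaves at most $n_I\le N/B$ non-isolated vertices when contracted.

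To obtain such a forest, take a snapshot after each execution of Step~1 and after each move. It consists of the pairs $x\rho(x)$, together with the edges of $Y$ that are not images of edges of $Q$. Every edge of $Y$ is a walk of length at most $3$ in $E(Q)$ and the current snapshot. Hence every pair of the next snapshot is such a walk of length at most $7$, and we record that walk. The $O(t)$ snapshots occupy $O(t^3Nb_0^{-3/4})=O(N)$ words. Lemma~\ref{lem:unroll} finishes the proof.
\end{proof}

\section{Deterministic $O(\log D+\log\log_{m/n}h)$ connectivity}\label{sec:det}

Given a linear order on the vertices of a graph, let $\mathrm{WR}(v)$ be the set of vertices $u$ such that $u$ is the smallest vertex on some $u$--$v$ path of length at most $D$. In particular, $v\in\mathrm{WR}(v)$.

\begin{lemma}[van den Heuvel et al.\ \cite{HOQRS17}]\label{lem:wcol}
For $h\ge4$, every graph with no $K_h$ minor has a linear order in which $|\mathrm{WR}(v)|\le\binom{D+h-2}{h-2}(h-3)(2D+1)$ for all $v$.
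\end{lemma}

This bound is at most $K:=h^{3D}$. We use the order only in the analysis.

\begin{lemma}\label{lem:paths}
There is a constant $c$ with the following property. Let $h\ge4$, and let $Q$ have no $K_h$ minor, diameter at most $D$, and at most $N/h^{cD^3}$ vertices. Then one can deterministically find a forest in $Q$ whose contraction leaves at most $2N/n^{\delta/2}$ non-isolated vertices, in $O(\log D)$ rounds and space $O(N)$.
\end{lemma}

\begin{proof}
If $Q$ is nonempty, then $D\le\log N$. Give the $j$-th edge the cost $1+2^{-j}$. Cheapest paths are then unique, they are shortest paths, and their subpaths are cheapest paths. Two paths can be compared by looking at their edge lists.

We store a set $\mathcal P$ of directed paths of length at most $D$, each as a list of vertices. For each ordered pair of ends we keep only the cheapest path found so far. Initially $\mathcal P$ consists of all paths of length $0$ and $1$. Since $Q$ has at most $K|V(Q)|$ edges, initially $|\mathcal P|\le3K|V(Q)|$.

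Let $w(x)$ be the number of stored paths that start at $x$. The \emph{weight} of a stored path that ends at $x$ is $w(x)$. A vertex $a$ is a \emph{hub} if $w(a)>n^{\delta/2}$. A hub remains a hub. The paths starting at any other vertex fit on one machine.

\begin{framed}\noindent
\textbf{Algorithm 2: Path doubling with blockers.} Repeat $\lceil\log D\rceil$ times:
\begin{enumerate}
\item Set $Z(a)=\emptyset$ for all $a$. Each non-hub $a$ does the following $K$ times. Consider the stored paths from $a$ that avoid $Z(a)$. Add to $Z(a)$ every vertex $z\ne a$ such that the paths among these that contain $z$ carry at least a $1/(2K)$ fraction of their total weight.
\item A stored path from a non-hub $a$ is \emph{free} if it avoids $Z(a)$. A stored path is \emph{climbing} if its vertex list has a subsequence $z_0,\dots,z_r$ with $r\ge0$, from its first to its last vertex, such that $z_{i+1}\in Z(z_i)$ for all $i<r$.
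\item Form all concatenations of a free path, a stored path, and a climbing path, in this order. Insert into $\mathcal P$ those that are paths of length at most $D$, together with all their subpaths.
\end{enumerate}
\end{framed}

\emph{Space.} Let $o(a)$ be the total weight of the stored paths from $a$ on which $a$ is the smallest vertex. If such a path ends at $x$, then $a\in\mathrm{WR}(x)$. Therefore $\sum_ao(a)\le K\sum_xw(x)=K|\mathcal P|$.

Every other stored path from $a$ meets $\mathrm{WR}(a)\setminus\{a\}$. Hence, as long as the paths avoiding $Z(a)$ weigh more than $2o(a)$, each pass of Step~1 adds a new vertex of $\mathrm{WR}(a)\setminus\{a\}$ to $Z(a)$. This happens at most $K-1$ times, so the free paths from $a$ weigh at most $2o(a)$. It follows that there are at most $2K|\mathcal P|$ concatenations of a free path and a stored path.

One pass adds at most $2KD$ vertices, so $|Z(a)|\le2K^2D$. Thus at most $(2K^2D+1)^D$ climbing paths start at any vertex. Consequently, one iteration multiplies $|\mathcal P|$ by at most $h^{O(D^2)}$, and it takes $O(1)$ rounds. If $c$ is large enough, then $|\mathcal P|\le N$ throughout and all intermediate data fit in $O(N)$ words. In particular, there are at most $N/n^{\delta/2}$ hubs at the end.

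\emph{Progress.} Fix a vertex $v$. Take the cheapest path from $v$ to the vertex of smallest identifier in its component. Let $\pi$ be this path, cut at the first vertex that is a hub at the end, if there is one. Suppose that before some iteration $\pi$ is divided at $v_0,\dots,v_s$ into $s$ nontrivial pieces, all of whose subpaths are stored. Initially this holds with $s\le D$.

For each even $j<s$, start at $z=v_j$. As long as the part of $\pi$ from $z$ to $v_{j+1}$ meets $Z(z)$, advance $z$ to such a vertex. Call the result $y_j$. The part from $v_j$ to $y_j$ is climbing. The part from $y_j$ to $v_{j+1}$ is free, unless $y_j=v_s$.

Hence, when $j+2<s$, Step~3 stores the part from $y_j$ to $y_{j+2}$, by cutting it at $v_{j+1}$ and $v_{j+2}$. The part from $v_0$ to $y_0$ is already stored. The part from the last $y_j$ to $v_s$ is either already stored, or it is a free path followed by a stored path and a trivial climbing path. So after the iteration, $\pi$ has a division of the same kind into $s'\le\lceil s/2\rceil+1$ pieces. Since $s'-3\le(s-3)/2$, in the end $\pi$ is a concatenation of at most three stored paths.

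\emph{The forest.} In $O(1)$ rounds, each vertex picks the best vertex that it can reach by at most three stored paths, preferring hubs first and small identifiers second. By the above, it picks a hub or the vertex of smallest identifier in its component. Apply Lemma~\ref{lem:unroll} with $t=1$, walks of length at most $3D$, and the set $U$ of picked vertices. A component without hubs becomes one tree. A component with $q\ge1$ hubs becomes at most $q+1\le2q$ trees.
\end{proof}

\begin{theorem}\label{thm:det}
Let $G$ have diameter at most $D$ and no $K_h$ minor. Without knowing $D$ or $h$, one can deterministically find the components and a spanning forest of $G$ in $O(\log D+\log\log_{m/n}h)$ rounds, with local space $O(n^\delta)$ and global space $O(m+n)$.
\end{theorem}

\begin{proof}
Suppose first that $D$ and $h\ge4$ are known. Apply Lemma~\ref{lem:reduce} with $b=N/n$ and $B=\max\{b,h^{cD^3}\}$. This takes $O(\log D+\log\log_{m/n}h)$ rounds. The contracted graph is a minor of $G$, so Lemma~\ref{lem:paths} applies to it. Finally, apply Lemma~\ref{lem:reduce} with $b=n^{\delta/2}/2$ and $B=2N$. This takes $O(\log D)$ rounds and leaves no edge.

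If the parameters are unknown, try $D=2^\tau$ and $h=\lceil N/n\rceil^{2^\tau}$, capped at $n$ and $n+1$ respectively, for $\tau=1,2,4,\dots$. Abort an attempt that is about to exceed its space bound. Any completed attempt returns a forest of $G$, and we accept it if no edge joins two of its trees. An attempt takes $O(\tau)$ rounds, so the last attempt dominates the total.
\end{proof}

\section{Selectors and sparse covers}\label{sec:covers}

We now turn to arbitrary graphs $G=(V,E)$. Since $D$ is only an upper bound, we assume from here on that $D\ge\log\log n$. The scales are
\[
B_i=2^{D^{4i+2}}\quad(i\ge0),\qquad\text{so that}\qquad B_{i+1}=B_i^{D^4}.
\]
For large $n$, the number $B_0$ exceeds every fixed power of $\log n$ and every quantity $D^{O(\log D)}$. We put $H=D^{33}$. We also assume $|V|\le N/B_1$, which will be arranged in Section~\ref{sec:rand}. All auxiliary graphs have their vertices in $V$. By construction, all auxiliary edges, maps, and labels stay within components of $G$.

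Every direct probability estimate below fails with probability at most $e^{-\log^2n}$. Our construction is recursive, with $O(\log\log\log n)$ stages. If each guarantee of one stage fails with probability at most $\xi$, then a union bound gives $n^{O(1)}(\xi+e^{-\log^2n})$ for the next stage. All failure probabilities therefore remain $n^{-\omega(1)}$. We write \emph{w.o.p.}\ (with overwhelming probability) and do not track them further.

\subsection{Selectors}

Consider maps $g:V\to V$ and $\eta:V\to\{0,\dots,H\}\cup\{\infty\}$, where $g(v)$ lies in the component of $v$. We call $g(v)$ the \emph{label} and $\eta(v)$ the \emph{height} of $v$. The labels of vertices of infinite height are \emph{exits}.

The \emph{summary} $\Top(S)$ of a nonempty set $S$ consists of the largest height in $S$, and the set of labels of the vertices of $S$ that attain it. If this height is infinite, only the smallest such label is kept. Clearly $\Top(S)$ and $\Top(S')$ determine $\Top(S\cup S')$.

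\begin{definition}
A random pair $(g,\eta)$ is a \emph{selector of type $(\alpha,\beta)$} if
\begin{enumerate}
\item[(i)] w.o.p.\ it has at most $N/B_\beta$ exits, and
\item[(ii)] for every fixed set $S$ within one component of $G$, w.o.p.\ $\Top(S)$ has at most $B_\alpha$ labels.
\end{enumerate}
\end{definition}

Property (ii) also applies to a random set $S$ that is independent of the selector.

\begin{lemma}\label{lem:base}
For every $\alpha\ge0$, a selector of type $(\alpha,\alpha+8)$ with finite heights below $2D^{32}$ can be built in $O(1)$ rounds and space $O(N/B_0)$.
\end{lemma}

\begin{proof}
Order $V$ at random, by sorting random keys of polylogarithmic length. Let $A_0=V$, and let $A_{j+1}$ consist of the first $\lfloor|A_j|/\sqrt{B_\alpha}\rfloor$ vertices. Put $g(v)=v$. Put $\eta(v)=\infty$ if $v\in A_{2D^{32}}$, and $\eta(v)=\max\{j:v\in A_j\}$ otherwise. There are at most $n/B_\alpha^{D^{32}}=n/B_{\alpha+8}$ exits. If $|S\cap A_j|>B_\alpha$, then $S$ misses $A_{j+1}$ with probability at most $e^{-\sqrt{B_\alpha}/2}$.
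\end{proof}

For summaries, write $\sigma\preceq\sigma'$ if $\sigma'$ has infinite height, or has larger height than $\sigma$, or has the same height and contains all labels of $\sigma$. This relation is transitive, and $S\subseteq S'$ implies $\Top(S)\preceq\Top(S')$.

Given a sequence $\sigma_0,\dots,\sigma_{2H+2}$ of summaries, take the first even $r$ for which $\sigma_r$ and $\sigma_{r+2}$ have the same height, if there is one. The smallest label of $\sigma_r$ is the \emph{home} of the sequence. The next lemma is a ball-growing argument in the spirit of sparse covers \cite{AP90} and least-element lists \cite{Coh97}.

\begin{lemma}\label{lem:sandwich}
Suppose that $\sigma_r\preceq\sigma'_{r+1}$ and $\sigma'_r\preceq\sigma_{r+1}$ for $0\le r\le2H+1$, and that all $\sigma_r$ have finite height. Then $(\sigma_r)$ has a home, and this home is a label of some $\sigma'_r$.
\end{lemma}

\begin{proof}
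The $H+2$ heights of $\sigma_0,\sigma_2,\dots,\sigma_{2H+2}$ are nondecreasing and lie in $\{0,\dots,H\}$. So two consecutive ones are equal. For the first such $r$, the three summaries $\sigma_r\preceq\sigma'_{r+1}\preceq\sigma_{r+2}$ have the same height. Hence $\sigma'_{r+1}$ contains all labels of $\sigma_r$.
\end{proof}

\subsection{Halving distances}

A vertex is \emph{finished} once it has been assigned an exit that lies in its own component. The next lemma replaces short walks by walks of length three, except near a few bad edges. The bound on their number is a sampling argument in the style of \cite{KKT95}.

\begin{lemma}\label{lem:bridge}
Let $X$ be a graph with at most $M$ edges, let $b\ge B_\alpha^2$, and let $f:V(X)\to V$ take at most $M/b$ values. Suppose we are given a selector of type $(\alpha,\beta)$ that is independent of $X$ and $f$. In $O(\log D)$ rounds one can w.o.p.\ finish some vertices, mark at most $M/b^{20}$ edges of $X$ as \emph{bad}, and build a graph $Y$, such that the following holds:
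\begin{quote}
if a walk of length at most $6$ in $X$ leads from an unfinished vertex $x$ to a vertex $y$ and has no bad edge, then $\dist_Y(x,y)\le3$.
\end{quote}
With $M'=(|V(X)|+M/\sqrt b)\log D$, the graph $Y$ has $O(M')$ edges, and the space used is $O(B_\alpha^2|E(X)|+M')$. If the property is required only for walks of length $1$, then space $O(|E(X)|+M')$ suffices.
\end{lemma}

\begin{proof}
Put $r^*=12(H+1)$.

\emph{Reducing the number of values.} We repeatedly replace $f$ by a partial map with at most $M/a$ values, starting from $a=b$. For every map $f$ that occurs, we put all edges $xf(x)$ into $Y$. The invariant is that every walk of length at most $6$ in $X$ either lies in the domain of $f$, or has its ends within distance $3$ in $Y$.

Let $X_f$ be the simple graph on the values of $f$ with the edges $f(x)f(y)$ for $xy\in E(X)$. A value is \emph{heavy} if its degree in $X_f$ exceeds $a^{1/12}$. Join in $Y$ the ends of each walk of length at most $6$ in $X_f$ that has no heavy value. There are $O(M/\sqrt a)$ such walks. If no value is heavy, we are done.

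Otherwise, make each value a leader with probability $a^{-1/24}/2$. W.o.p.\ every heavy value has a neighboring leader. Since $M/a>a^{1/12}$, w.o.p.\ there are at most $M/a^{25/24}$ leaders. Replace each value within distance $7$ of a leader by such a leader, make $f$ undefined elsewhere, and replace $a$ by $a^{25/24}$. A walk whose image contained a heavy value stays in the domain, so the invariant is preserved. After $O(\log D)$ such steps, each of $O(1)$ rounds, we have $a\ge b^{100r^*}$.

\emph{Sampling.} Regard each edge $xy$ inside the domain as two arcs, $f(x)\to f(y)$ and $f(y)\to f(x)$, keeping loops and multiplicities. Put $s=\lceil b^{22}\rceil$ and $S_0(u)=\{u\}$. For each $0\le r<r^*$, every value $u$ that has outgoing arcs draws $s$ of them, uniformly and independently. Define
\[
S_{r+1}(u)=S_r(u)\cup\bigcup_{u\to u'\text{ drawn for }r}S_r(u'),\qquad \sigma_r(u)=\Top(S_r(u)).
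\]
All draws are made at once. The sets $S_r(u)$ are then obtained by composing the drawn relations over index intervals of doubling length. This takes $O(\log D)$ rounds and $O((r^*)^2(s+1)^{r^*})\le\sqrt a$ words per value. The sets are independent of the selector, so w.o.p.\ every $\sigma_r(u)$ has at most $B_\alpha$ labels.

An edge is bad if one of its two arcs $u\to u'$ has $\sigma_r(u')\not\preceq\sigma_{r+1}(u)$ for some $r$. To count bad edges, fix $u$ and $r$, and condition on the selector and on the draws for smaller indices. There are at most $(H+1)(n+1)^{B_\alpha}$ summaries $\sigma$ with finite height and at most $B_\alpha$ labels. Suppose that more than a $b^{-21}$ fraction of the arcs $u\to u'$ have $\sigma_r(u')\not\preceq\sigma$. Then $u$ draws none of these arcs with probability at most $e^{-b}\le e^{-B_\alpha^2}$. By a union bound, w.o.p.\ this happens for no $\sigma$.

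Every drawn arc satisfies $\sigma_r(u')\preceq\sigma_{r+1}(u)$, and so does every arc if $\sigma_{r+1}(u)$ has infinite height. Hence at most a $b^{-21}$ fraction of the arcs leaving $u$ violate this relation. Summing over $u$ and $r$, at most $2r^*Mb^{-21}\le M/b^{20}$ edges are bad.

\emph{Completing $Y$.} If $f(x)$ has a summary of infinite height, finish $x$ with its label. Attach to each value $u$ the sequence $(\sigma_{6r}(u))_{0\le r\le2H+2}$. Join $u$ in $Y$ to all labels of its sequence. Also join each $x$ to the home of the sequence of $f(x)$, if it exists.

Consider a walk as in the statement that lies in the domain of $f$. Since it has no bad edge, Lemma~\ref{lem:sandwich} applies to the sequences of $f(x)$ and $f(y)$. So $Y$ contains the walk from $x$ through the home of $f(x)$ and through $f(y)$ to $y$.

Testing whether an edge is bad needs $O(r^*B_\alpha)=O(B_\alpha^2)$ words. For walks of length $1$ we use a cheaper test. Mark an edge $xy$ inside the domain only if $x$ is unfinished and the home of $f(x)$ is undefined or absent from the sequence of $f(y)$, or if the same holds with $x$ and $y$ exchanged. This takes $O(1)$ lookups per edge. By Lemma~\ref{lem:sandwich}, it marks only edges that are bad in the first sense.
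\end{proof}

At each degree scale, bad edges are so rare that all short walks through them can be listed.

\begin{lemma}\label{lem:halve}
Let $X$ be a graph with $M$ edges and no isolated vertices, and suppose we are given an independent selector of type $(\alpha,\beta)$. In $O(\log D)$ rounds and space $O(B_\alpha^{16}M)$, one can w.o.p.\ finish some vertices and build a graph $X'$ with at most $B_\alpha^{16}M$ edges, such that $\dist_{X'}(x,y)\le3$ whenever $x$ is unfinished and $\dist_X(x,y)\le6$.
\end{lemma}

\begin{proof}
Put $d_j=B_\alpha^{3\cdot2^j}$ for $0\le j\le D$, so that $d_D\ge n$. Join in $X'$ the ends of every walk of length at most $6$ whose vertices all have degree at most $d_0$. There are $O(Md_0^5)=O(B_\alpha^{15}M)$ such walks.

Now treat all $j\ge1$ in parallel, writing $d=d_j$. Consider the subgraph induced by the vertices that have degree at most $d$ and lie within distance $6$ of a vertex of degree above $\sqrt d$. Let $f$ map each of them to such a vertex. Then $f$ has at most $2M/\sqrt d$ values, so Lemma~\ref{lem:bridge} applies with $b=\sqrt d/2$. Add the resulting graph $Y$ to $X'$. There are at most $M/b^{20}\le M/d^6$ bad edges, and each lies on $O(d^5)$ walks of length at most $6$ in this subgraph. Join the ends of all these walks too.

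A walk of length at most $6$ whose largest degree is in $(d_{j-1},d_j]$ lies in the $j$-th subgraph. So $X'$ has the required property. It has $O(B_\alpha^{15}M+MD\log D)\le B_\alpha^{16}M$ edges.
\end{proof}

\subsection{Covering all short walks}

\begin{lemma}\label{lem:cover}
Let $X$ have at most $N$ edges and at most $N/B_{\alpha+1}$ vertices. Suppose we are given $O(\log D)$ selectors of type $(\alpha,\beta)$ with $\beta\ge1$, independent of each other and of $X$. In $O(\log^2D)$ rounds and space $O(|E(X)|+N/B_0)$, one can w.o.p.\ give every vertex of $X$ a nonempty list of at most $B_\alpha^2$ labels, and finish some vertices using at most $N/B_{\beta-1}$ exits, such that the following holds:
\begin{quote}
for every walk of length at most $2D$ in $X$, either the lists of its ends intersect, or all its vertices are finished.
\end{quote}
\end{lemma}

\begin{proof}
Each step below uses a fresh selector. Apply the length-$1$ version of Lemma~\ref{lem:bridge} with $M=N$, $b=B_{\alpha+1}$, and $f$ the identity. Let $X_0$ consist of $Y$ and the bad edges. It has at most $N/b^{1/3}$ edges.

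Put $\ell=\lceil\log2D\rceil$. For $i<\ell+\log(2H+2)$, obtain $X_{i+1}$ from $X_i$ by Lemma~\ref{lem:halve}. Every $X_i$ has at most $B_\alpha^{O(\log D)}N/b^{1/3}\le N/b^{1/4}$ edges. Let $R_i$ be the reflexive and symmetric relation $\dist_{X_i}\le3$. Just before building $X_{i+1}$, finish every vertex that is $R_i$-related to an already finished vertex, by copying its exit.

Every vertex $x$ that is still unfinished once $X_i$ has been built satisfies:
\begin{enumerate}
\item[(a)] if $i\ge1$ and $x\,R_{i-1}\,z\,R_{i-1}\,y$, then $x\,R_i\,y$;
\item[(b)] if $\dist_X(x,y)\le2^i$, then $x\,R_i\,y$.
\end{enumerate}
Property (a) is Lemma~\ref{lem:halve}, and (b) holds for $i=0$ by construction. For $i\ge1$, let $z$ be within distance $2^{i-1}$ of both $x$ and $y$. By induction, $x\,R_{i-1}\,z$. So $z$ was unfinished when $X_{i-1}$ had been built, since otherwise $x$ would have copied its exit. By induction again, $z\,R_{i-1}\,y$, and (a) gives (b).

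For $0\le r\le2H+2$, write $r=2^{j_1}+2^{j_2}+\cdots$ with $j_1<j_2<\cdots$. Let $S_r(x)$ be the set of vertices reachable from $x$ by one step of $R_{\ell+j_1}$, then one step of $R_{\ell+j_2}$, and so on. In particular, $S_0(x)=\{x\}$. For $r\le2H+1$ we have
\begin{equation}\label{eq:nest}
S_r(y)\subseteq S_{r+1}(x)\qquad\text{if $x$ is unfinished and }x\,R_\ell\,y.
\end{equation}
To see this, suppose that the binary expansion of $r$ ends in exactly $q$ ones. Prepend the step from $x$ to $y$. Applying (a) $q$ times merges the first $q+1$ steps into one step of $R_{\ell+q}$, exactly as in the addition of $1$ to $r$. Each of these merges starts at $x$, so (a) does apply.

Using one more selector, compute all summaries $\Top(S_r(x))$. To do so, pass summaries along the edges of the graphs $X_i$, processing the steps from last to first. All intermediate sets are independent of this selector, so w.o.p.\ every message has at most $B_\alpha$ labels. For all $r$ together, this takes $O(\log D)$ rounds and space $O(HB_\alpha N/b^{1/4})=O(N/B_0)$. The list of $x$ consists of the labels of its $2H+3$ summaries. If one of these has infinite height, finish $x$.

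Let $F$ be the set of vertices finished so far. As a last step, finish all vertices that are $R_\ell$-related to $F$. Consider a walk of length at most $2D$ with ends $x$ and $y$. If $x,y\notin F$, then (b), \eqref{eq:nest}, and Lemma~\ref{lem:sandwich} show that their lists intersect. If an end lies in $F$, then by (b) every vertex of the walk outside $F$ is finished in the last step. The number of exits used is $O(\log D)\cdot N/B_\beta\le N/B_{\beta-1}$.
\end{proof}

\section{Doubling the range of a selector}\label{sec:merge}

This section proves the main lemma of the randomized algorithm.

\begin{lemma}\label{lem:merge}
Let $\alpha\ge0$, $w\ge8$, and $\mu=\alpha+w-2$. Suppose we are given $D^{O(1)}$ independent selectors of each of the types $(\alpha,\alpha+w)$ and $(\mu,\mu+w)$, with finite heights at most $H'\le H/2$. Then one can build a selector of type $(\alpha+3,\alpha+2w-4)$ with finite heights at most $H'+O(D^6)$, in $O(\log^2D)$ rounds and space $D^{O(1)}N/B_0$.
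\end{lemma}

We call the two given types \emph{lower} and \emph{upper}. If $B_{\alpha+w}>N$, then w.o.p.\ a lower selector has no exits, and we return it. So assume that $B_{\alpha+w}\le N$, and put $P=B_{\alpha+2}$.

For the analysis, fix a breadth-first spanning forest of $G$. It has depth at most $D$, and the algorithm does not know it. Every vertex counts as its own ancestor.

\begin{lemma}\label{lem:tree}
Let $q\ge2$ be an integer, and let $S$ consist of more than $q^D$ vertices of a rooted tree of depth at most $D$. Then some vertex has $q$ children whose subtrees all meet $S$.
\end{lemma}

\begin{proof}
Otherwise $S$ has at most $\sum_{i=0}^D(q-1)^i\le q^D$ ancestors.
\end{proof}

\subsection{Labeled samples}

Let $G'$ contain each edge of $G$ independently with probability $1/P$. W.o.p.\ it has at most $2N/P$ edges, and thus at most $N/B_{\alpha+1}$ non-isolated vertices. Apply Lemma~\ref{lem:cover} to these vertices, with lower selectors. This assigns exits $e(x)$ to some vertices $x$, and it uses at most $N/B_{\mu+1}$ exits.

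Form the graph on these exits that has an edge $e(x)e(y)$ for every edge $xy$ of $G'$ whose ends both have exits. Apply Lemma~\ref{lem:cover} to this graph, with upper selectors. The \emph{list} of $x$ is its list from the first application, together with the list of $e(x)$ from the second. We now regard $x$ as finished only if $e(x)$ was finished in the second application, and then $x$ inherits that exit.

We call the result a \emph{labeled sample}. W.o.p.\ its lists have size at most $2B_\mu^2$, it uses at most $N/B_{\mu+w-1}$ exits, and
\begin{equation}\label{eq:sample}
\text{distinct unfinished vertices $x,y$ with $\dist_{G'}(x,y)\le2D$ have a common label.}
\end{equation}
Indeed, if their first lists are disjoint, then all vertices of a shortest path between them have exits. So this path maps to a walk of length at most $2D$ in the second graph.

A labeled sample takes $O(\log^2D)$ rounds and space $O(N/B_0)$. The second lists are stored only at the vertices $e(x)$, and they are copied to $x$ on request.

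\subsection{The construction}

Take one more lower selector, and let $A_0$ be its set of exits. Put
\[
b_0=B_{\mu+2},\qquad d_i=b_i^{1/D^4},\qquad b_{i+1}=b_i\sqrt{d_i}.
\]
Order $A_0$ at random, and let $A_{i+1}$ consist of its first $\lfloor|A_i|/\sqrt{d_i}\rfloor$ vertices. Then $|A_i|\le N/b_i$, so only $O(D^4\log\log N)=O(D^5)$ of these sets are nonempty. Each nonempty $A_i$ has its own \emph{phase}. The phase uses $2D+2$ labeled samples $G'_j,G''_j$ for $0\le j\le D$. All labeled samples are built in parallel, from separate selectors and separate randomness.

Fix phase $i$ and one of its samples. A vertex $z\in A_i$ has a \emph{way out} in this sample if it is finished, or if it shares a label with a vertex of $A_{i+1}$. The way out leads to its exit in the first case, and otherwise to such a vertex of $A_{i+1}$. Two distinct vertices of $A_i$ are \emph{linked} in the sample if neither has a way out and they share a label.

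The sets $A_i$ are independent of the sample. So w.o.p.\ every label held by more than $d_i$ vertices of $A_i$ is also held by a vertex of $A_{i+1}$. Hence each vertex is linked to at most $2B_\mu^2d_i\le d_i^2$ others.

We describe the new selector by moving tokens. A vertex of finite height in the lower selector keeps its label and height. Every other vertex places a token on its exit in $A_0$. A token that takes a way out either reaches an exit of a sample, where it stays for good, or reaches $A_{i+1}$ and enters phase $i+1$.

\begin{framed}\noindent
\textbf{Algorithm 3: Phase $i$.} Put $L_0=A_i$, and give each $v\in L_0$ the \emph{witness set} $W_0(v)=\{v\}$. For $j=0,\dots,D$, perform \emph{step $j$}:
\begin{enumerate}
\item Each $v\in L_j$ with a way out in $G'_j$ sends its tokens there.
\item Each $v\in L_j$ that is linked in $G'_j$ to at least $P^{3D^2}$ vertices $v'\in L_j$ is \emph{promoted}. Its set $W_{j+1}(v)$ is the union of the sets $W_j(v')$. The tokens on the remaining vertices of $L_j$ \emph{stop}.
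\item A promoted vertex $v$ with a witness in $W_{j+1}(v)$ that has a way out in $G''_j$ sends its tokens there, and $v$ is removed. Two remaining promoted vertices \emph{conflict} if they have witnesses that are equal or linked in $G''_j$.
\item For $x=n,n^{2/3},n^{4/9},\dots$, as long as $x>B_0$, mark each remaining vertex independently with probability $x^{-1/2}$. Each unmarked vertex in conflict with a marked one hands its tokens to such a vertex and is removed. The final survivors form $L_{j+1}$.
\end{enumerate}
\end{framed}

Line~4 is a standard sparsification from ruling set algorithms; compare \cite{GV07}.

If the token of $v$ reaches an exit of a sample, then this exit becomes the label of $v$, and the height of $v$ is $\infty$. If the token stops at $z$ in step $j$ of phase $i$, then $v$ gets the label $z$ and the height $H'+1+i(D+1)+j$. The next claim shows that w.o.p.\ one of these two things happens to every token.

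\subsection{Analysis}

\begin{claim}\label{clm:depth}
In every phase, w.o.p.\ no vertex is promoted in step $D$.
\end{claim}

\begin{proof}
We show by induction on $j$ that every $v\in L_j$ can be assigned an \emph{anchor}, with two properties. The anchor of $v$ has depth at most $D-j$ and is an ancestor of a vertex of $W_j(v)$. Moreover, no vertex is the anchor of more than $B_0$ members of $L_j$. For $j=0$, each vertex is its own anchor.

Let $v$ be promoted in step $j$. The vertices of $L_j$ linked to $v$ have at least $P^{3D^2}/B_0>(P^{D+1})^D$ distinct anchors, all in one tree. By Lemma~\ref{lem:tree}, some vertex $u$ has $P^{D+1}$ children whose subtrees contain such anchors. Then $u$ has depth at most $D-j-1$, which is impossible if $j=D$. For $j<D$, make $u$ the new anchor of $v$.

Each of these $P^{D+1}$ subtrees contains a vertex of $W_{j+1}(v)$. This gives $P^{D+1}$ edge-disjoint paths of length at most $D$ from witnesses of $v$ to $u$. They are chosen independently of $G''_j$, and each lies in $G''_j$ with probability at least $P^{-D}$. So w.o.p.\ one of them does.

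Now take two promoted vertices that have the same new anchor and survive line~3. They have witnesses within distance $2D$ of each other in $G''_j$, and these witnesses have no way out. By \eqref{eq:sample}, the two vertices conflict. Thus each anchor defines a clique of conflicts, and this clique is fixed before line~4.

Suppose that such a clique has at most $x$ remaining members before the pass with parameter $x$. If it has more than $x^{2/3}$ members, then w.o.p.\ at least one and at most $x^{2/3}$ of them are marked, and only the marked ones survive. In either case at most $x^{2/3}$ members remain. So at most $B_0$ remain at the end, which completes the induction.
\end{proof}

\begin{claim}\label{clm:hit}
Let $S\subseteq L_j$ lie in one component of $G$ and be determined by the choices that precede step $j$. If $|S|>B_{\alpha+3}$, then w.o.p.\ some vertex of $S$ has a way out in $G'_j$ or is promoted in step $j$.
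\end{claim}

\begin{proof}
We have $B_{\alpha+3}=P^{D^4}\ge(P^{4D^2})^D$. By Lemma~\ref{lem:tree}, there are $P^{4D^2}$ vertices of $S$ with edge-disjoint paths of length at most $D$ to a common vertex. These paths are independent of $G'_j$, and in expectation at least $P^{4D^2-D}$ of them lie in $G'_j$. So w.o.p.\ more than $P^{3D^2}$ vertices of $S$ are pairwise within distance $2D$ in $G'_j$. If none of them has a way out, then they are pairwise linked by \eqref{eq:sample}, and all of them are promoted.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:merge}]
There are $O(D^6)$ steps and $O(D^6)$ samples in total. This gives the bound on the heights. It also shows that the number of exits is $O(D^6)\cdot N/B_{\mu+w-1}\le N/B_{\alpha+2w-4}$.

For property (ii), fix a set $S$ within one component. If no vertex of $S$ has a token, then $\Top(S)$ is the same as for the lower selector. If some token of $S$ reaches an exit of a sample, then $\Top(S)$ has one label. Otherwise, consider the last step in which tokens of $S$ take part. All of these tokens stop in that step, and their positions are exactly the labels of $\Top(S)$. Apply Claim~\ref{clm:hit}, at every step of every phase, to the positions of the tokens of $S$. It shows that w.o.p.\ there are at most $B_{\alpha+3}$ such labels.

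It remains to implement the phases quickly. The decisions in a phase do not depend on the tokens, so all phases can run in parallel. In phase $i$, fetch the lists of the vertices of $A_i$, find the ways out, and list all links. The union of the links over the $2D+2$ samples is a graph of maximum degree at most $d_i^3$. In this graph, the witnesses of a vertex lie within distance $D+1$ of it, and conflicting vertices lie within distance $2D+3$ of each other.

Line~4 has $O(\log\log n)=O(D)$ passes. So, once all marks have been drawn, the decisions of a vertex during the whole phase depend only on its ball of radius $O(D^3)$. This ball has size $d_i^{O(D^3)}=b_i^{O(1/D)}$, which is $n^{o(1)}$ because $b_i\le N$. Graph exponentiation collects all balls in $O(\log D)$ rounds and space $|A_i|\,b_i^{O(1/D)}\le N/B_0$.

Each triple $(i,j,v)$ with $v\in L_j$ now knows where its tokens go next. Pointer jumping over the $O(D^6)$ steps finds the final position of every token in another $O(\log D)$ rounds.
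\end{proof}

\section{Randomized connectivity in arbitrary graphs}\label{sec:rand}

\begin{theorem}\label{thm:rand}
There is a randomized MPC algorithm with local space $O(n^\delta)$ and global space $O(m+n)$ that finds the components of any graph $G$ and never returns a wrong answer. If $G$ has diameter at most $D$, then with probability $1-n^{-\omega(1)}$ it stops within
\[
O\big((\log D+\log\log\log n)^2\cdot\log\log\log n\big)
\]
rounds. It does not need to know $D$.
\end{theorem}

\begin{proof}
Suppose first that a bound $D\ge\log\log n$ is known. Put $t=\lceil\log\log\log N\rceil=O(\log D)$. By Lemma~\ref{lem:reduce}, in $O(t\log D)$ rounds we can contract $G$ to at most $N/B_{3t+1}$ non-isolated vertices. From now on, $G$ denotes the graph on these vertices.

Put $w_i=2^i+7$, so that $w_0=8$ and $w_{i+1}=2w_i-7$. By Lemmas \ref{lem:base} and \ref{lem:merge}, for every $i\le t$ and $\alpha\ge3i$, a selector of type $(\alpha,\alpha+w_i)$ can be built by a recursion of depth $i$. Its finite heights are at most $2D^{32}+O(iD^6)\le H/2$. Every call gets its own recursive calls, which provides the required independence.

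We build $O(\log D)$ independent selectors of type $(3t,3t+w_t)$ in this way. There are $D^{O(t)}$ calls in total, so they use space $D^{O(\log D)}N/B_0=O(N)$. The edges of $G$ are not copied, since each machine draws all samples of its own edges locally. Calls at the same depth run in parallel, so this takes $O(t\log^2D)$ rounds.

Now apply Lemma~\ref{lem:cover} to $G$ itself with these selectors. Since $w_t-1>\log\log N$, we have $B_{3t+w_t-1}>N$, and so no vertex is finished. Hence any two vertices of one component have a common label. Each label computes the smallest identifier among the vertices that hold it. Each vertex then takes the minimum over its labels, which is the smallest identifier in its component.

If $D$ is unknown, start with the guess $\lceil\log\log n\rceil$, and square it (up to $n$) after each unsuccessful attempt. Abort an attempt that is about to exceed its time or space bound. The value computed for a vertex always names a vertex of its own component. So the output is correct exactly when it agrees across every edge, and we can check this in $O(1)$ rounds. The costs of the attempts grow geometrically, which gives the stated bound.
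\end{proof}

\section{Conclusions}

We have improved the $O(\log D+\log\log_{m/n}n)$ bound in two directions. For deterministic algorithms, the second term needs to depend only on the largest clique minor. For randomized algorithms, the dependence on $n$ drops to a polynomial in $\log\log\log n$ on all graphs, at the price of a quadratic dependence on $\log D$.

We have neither proved nor refuted that $O(\log D)$ rounds suffice for all graphs. Our randomized bound loses in two places: each of the $O(\log D)$ halving steps costs $O(\log D)$ rounds, and the recursion over scales has depth $O(\log\log\log n)$.

It is also open whether Theorem~\ref{thm:rand} can be derandomized. Claims \ref{clm:depth} and \ref{clm:hit} require the samples to retain paths of a forest that the algorithm does not know. It is therefore unclear which cost function the method of conditional expectations could evaluate.

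\begin{thebibliography}{BDELM19}\small

\bibitem[AP90]{AP90} B. Awerbuch and D. Peleg. Sparse partitions. In \emph{FOCS}, 1990.

\bibitem[ASSWZ18]{ASSWZ18} A. Andoni, Z. Song, C. Stein, Z. Wang, and P. Zhong. Parallel graph connectivity in log diameter rounds. In \emph{FOCS}, 2018. arXiv:1805.03055.

\bibitem[BDELM19]{BDELM19} S. Behnezhad, L. Dhulipala, H. Esfandiari, J. {\L}\k{a}cki, and V. Mirrokni. Near-optimal massively parallel graph connectivity. In \emph{FOCS}, 2019. arXiv:1910.05385.

\bibitem[BLMOU23]{BLMOU23} A. Balliu, R. Latypov, Y. Maus, D. Olivetti, and J. Uitto. Optimal deterministic massively parallel connectivity on forests. In \emph{SODA}, 2023. arXiv:2211.03530.

\bibitem[CC22]{CC22} S. Coy and A. Czumaj. Deterministic massively parallel connectivity. In \emph{STOC}, 2022. Statements are cited from arXiv:2108.04102 (August 2021).

\bibitem[Coh97]{Coh97} E. Cohen. Size-estimation framework with applications to transitive closure and reachability. \emph{Journal of Computer and System Sciences}, 55(3), 1997.

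\bibitem[CZ24]{CZ24} Y.-J. Chang and D. W. Zheng. Fully scalable massively parallel algorithms for embedded planar graphs. In \emph{SODA}, 2024.

\bibitem[FGG22]{FGG22} M. Fischer, J. Giliberti, and C. Grunau. Improved deterministic connectivity in massively parallel computation. In \emph{DISC}, 2022. arXiv:2206.01568.

\bibitem[GSZ11]{GSZ11} M. T. Goodrich, N. Sitchinava, and Q. Zhang. Sorting, searching, and simulation in the MapReduce framework. In \emph{ISAAC}, 2011.

\bibitem[GV07]{GV07} B. Gfeller and E. Vicari. A randomized distributed algorithm for the maximal independent set problem in growth-bounded graphs. In \emph{PODC}, 2007.

\bibitem[HOQRS17]{HOQRS17} J. van den Heuvel, P. Ossona de Mendez, D. Quiroz, R. Rabinovich, and S. Siebertz. On the generalised colouring numbers of graphs that exclude a fixed minor. \emph{European Journal of Combinatorics}, 66, 2017. arXiv:1602.09052.

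\bibitem[HT23]{HT23} J. Holm and J. T\v{e}tek. Massively parallel computation on embedded planar graphs. In \emph{SODA}, 2023.

\bibitem[KKT95]{KKT95} D. R. Karger, P. N. Klein, and R. E. Tarjan. A randomized linear-time algorithm to find minimum spanning trees. \emph{Journal of the ACM}, 42(2), 1995.

\bibitem[KSV10]{KSV10} H. Karloff, S. Suri, and S. Vassilvitskii. A model of computation for MapReduce. In \emph{SODA}, 2010.

\bibitem[LW10]{LW10} C. Lenzen and R. Wattenhofer. Brief announcement: Exponential speed-up of local algorithms using non-local communication. In \emph{PODC}, 2010.

\end{thebibliography}

\end{document}
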